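\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbM}{\mathbb{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\sfK}{\mathsf{K}}
\newcommand{\sfS}{\mathsf{S}}
\newcommand{\sfT}{\mathsf{T}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bv}{\mathbf{v}}
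\newcommand{\by}{\mathbf{y}}
\newcommand{\tv}{\tilde{\mathbf{v}}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Ent}{\mathsf{Ent}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\e}{\varepsilon}
\newcommand{\intt}{\int_{\T^d}}
\renewcommand{\d}{\mathsf{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title[Hydrodynamic limit in several dimensions]{Hydrodynamic limit for Langevin and Brownian particles with short-range repulsion in several dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the nonlinear diffusion equation $\partial_t\rho=\Delta P(\rho)$, with $P$ the thermodynamic pressure, from $N$ particles interacting through a smooth radial repulsive potential whose range is comparable to the distance between particles. The result holds for Brownian particles in every dimension, and for Langevin particles with fixed microscopic friction in dimensions $d\le3$. It is valid on every finite time interval, for initial laws with entropy of order $N$, and with no assumption on the phase diagram. This extends one-dimensional theorems of Varadhan and of Olla and Varadhan. Following a strategy of Choi and Tse, we combine Kramers' coarse-graining map with an evolution-variational-like inequality in the Wasserstein distance. That inequality controls the determinant of the microscopic stress. Since a particle with degenerate stress is mechanically unstable, it also yields the uniform integrability of the stress, which was the missing estimate in several dimensions.
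\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We consider $N$ particles on the torus $\T^d=\R^d/\Z^d$, $d\ge1$, governed by the Langevin equations
\begin{align}\label{eq:langevin}
\left\{\quad\begin{aligned}
dx_i&=\gamma\, v_i\,dt\,,\\
dv_i&=-\gamma\,\nabla_iH(\bx)\,dt-\gamma^2v_i\,dt+\sqrt2\,\gamma\,dB_i\,,
\end{aligned}\right.\qquad i=1,\dots,N\,.
\end{align}
Here $\bx=(x_1,\dots,x_N)$, $\bv=(v_1,\dots,v_N)$, the $B_i$ are independent Brownian motions, and
\[
H(\bx):=\sum_{i<j}V(z_{ij})\,,\qquad z_{ij}:=\frac{x_i-x_j}{\e}\,,\qquad \e:=N^{-1/d}\,.
\]
The potential $V$ is repulsive and compactly supported, so a typical particle interacts with order one strength with a bounded number of neighbours. We also consider the overdamped system
\begin{align}\label{eq:brownian}
dx_i=-\nabla_iH(\bx)\,dt+\sqrt2\,dB_i\,,\qquad i=1,\dots,N\,.
\end{align}

As $N\to\infty$ and $\gamma=\gamma_N\to\infty$, the empirical measure $\mu^N_t:=\frac1N\sum_i\delta_{x_i(t)}$ of either system is expected to converge to the solution of
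\begin{align}\label{eq:limit}
\partial_t\rho_t=\Delta P(\rho_t)\,,\qquad x\in\T^d\,.
\end{align}
The function $P$ is the equilibrium pressure. It is defined from the partition functions by
\begin{align}\label{eq:pressure}
Z_n(\Lambda):=\frac1{n!}\int_{\Lambda^n}e^{-H^0(\by)}\,d\by\,,\qquad \psi(\rho):=-\lim_{\substack{\Lambda\uparrow\R^d\\ n/|\Lambda|\to\rho}}\frac{\log Z_n(\Lambda)}{|\Lambda|}\,,\qquad P(\rho):=\rho\psi'(\rho)-\psi(\rho)\,,
\end{align}
where $H^0(\by):=\sum_{k<l}V(y_k-y_l)$. The pressure is continuous and nondecreasing. It is constant across a first-order phase transition, in which case \eqref{eq:limit} is a degenerate equation of Stefan type. In this paper we prove the convergence in several dimensions, whether or not such transitions occur.

\subsubsection*{Formal derivation of the nonlinear diffusion equation}
Write $\nabla V(z)=-w(z)z$ with $w\ge0$. For a smooth function $g$, It\^o's formula and the antisymmetry of the forces give
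\[
\frac{d}{dt}\,\E\,\frac1N\sum_i\Bigl(g(x_i)+\frac{v_i}{\gamma}\cdot\nabla g(x_i)\Bigr)\simeq \E\,\frac1N\sum_iD^2g(x_i):\Bigl(v_i\otimes v_i+\frac12\sum_{j}w(z_{ij})\,z_{ij}\otimes z_{ij}\Bigr).
\]
The matrix on the right is the microscopic stress. In local equilibrium at density $\rho$, its average per unit volume is $P(\rho)\Id$ by the virial theorem, and \eqref{eq:limit} follows.

The difficulty is that the stress is quadratic in the local number of particles, and an entropy bound controls it only in $L^1$. A vanishing fraction of the particles, arranged for instance in dense chains under compression, could carry a finite part of the stress without being seen by any statement on local equilibrium. For $d=1$ the stress is a nonnegative scalar, and an estimate of $H^{-1}$ type bounds its product with the density. For $d\ge2$ the same computation pairs a matrix with second derivatives of the Green function, and the result has no sign.

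\subsubsection*{Microscopic form of \eqref{eq:langevin}}
In the variables $q_i=x_i/\e$ and $\tau=\gamma t/\e$, the system \eqref{eq:langevin} reads
\[
dq_i=v_i\,d\tau\,,\qquad dv_i=-\sum_{j\ne i}\nabla V(q_i-q_j)\,d\tau-\kappa v_i\,d\tau+\sqrt{2\kappa}\,d\tilde B_i\,,\qquad \kappa:=\gamma\e\,.
\]
This is a fluid of unit mean density in a bath of unit temperature. A fixed friction $\kappa>0$ corresponds to $\gamma=\kappa N^{1/d}$, and $t=\e^2\tau/\kappa$ is then the diffusive time scale.

\subsubsection*{Earlier work and novelty}
In dimension one, \eqref{eq:limit} was derived from \eqref{eq:brownian} by Varadhan \cite{Var91}, and from \eqref{eq:langevin} with fixed $\kappa$ by Olla and Varadhan \cite{OV91}. Both works build on the entropy method of \cite{GPV88}; see \cite{Spo91} for background. For lattice Ginzburg--Landau models, phase transitions were treated in \cite{Rez90}.

For continuum particles in several dimensions, we know of two results. Uchiyama \cite{Uch00} proved the virial theorem and derived \eqref{eq:limit} from \eqref{eq:brownian} conditionally on an a priori moment bound for the local density. Tremoulet \cite{Tre02} treated \eqref{eq:langevin} by the relative entropy method of Yau \cite{Yau91}. That method needs initial data in local equilibrium and a smooth solution which stays away from phase transitions. To our knowledge, no unconditional extension of \cite{Var91,OV91} to $d\ge2$ has been available. We give one here for smooth radial potentials.

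Much more is known when each particle interacts weakly with many others. We mention the moderate regime \cite{Oel85}, and the recent derivations of the Vlasov--Poisson--Fokker--Planck equation in the mean-field regime \cite{BJS25,FW26,JW26}. In those regimes the particles become asymptotically independent. Here neighbouring particles remain correlated, and their correlations determine $P$.

Our strategy comes from the work of Choi and Tse \cite{CT22} on the overdamped limit of Vlasov--Fokker--Planck equations. They push the kinetic solution forward by Kramers' map $(x,v)\mapsto x+v/\gamma$ \cite{Kra40}, and compare the resulting intermediate system with the limit through an evolution variational inequality in the Wasserstein distance. Their argument uses a Lipschitz bound on the force. In our setting the Lipschitz constant is at least of order $\e^{-2}$, and we use the positivity of the stress in its place.

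\subsubsection*{Notation}
Differences of points of $\T^d$ stand for their shortest representatives in $\R^d$. We take $N$ so large that every microscopic length in use is small compared with $1/\e$. We write $\d_2$ for the $2$-Wasserstein distance between nonnegative measures of equal mass on $\T^d$, and $\Ent$ for relative entropy. For $f$ of zero mean, $\|f\|_{-1}:=\|\nabla\Delta^{-1}f\|_{L^2}$. The time $T>0$ is fixed, and $\bbM:=\bbP\otimes dt\otimes dx$ is the product measure on $\Omega\times(0,T)\times\T^d$. Constants $c,C>0$ never depend on $N$.

\subsubsection*{Outline of methodology}
The proof has three ingredients.
\begin{enumerate}[label=(\roman*)]
\item An intermediate system for the density $\varrho$, averaged over a few interaction ranges, obtained from the coarse-graining map.
\item An evolution-variational-like inequality for $\d_2^2(\lambda+\varrho,\lambda+\nu)$, where $\nu$ is a test density and $\lambda>0$ is a constant background.
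\item An estimate showing that crowded particles with degenerate stress are rare.
\end{enumerate}

We use (ii) twice. For $\nu=1$ it bounds $(\varrho\det\sfS)^{1/d}$ in $L^1$, where $\sfS$ is the interaction stress. This prevents concentration of the stress wherever $\sfS$ is elliptic. Where it is not, the neighbours of a particle lie close to a hyperplane, and the particle sits near a ridge of the potential. Such particles are controlled by (iii). Once the stress has been identified, we let $\lambda\to\infty$ in (ii) and obtain the $H^{-1}$ evolution variational inequality for \eqref{eq:limit}. No two-block estimate is needed. The background is essential in this step, because the free energy is not displacement convex if $P$ has a flat part and $d\ge2$.

Several tools are borrowed. The bound on the second derivative of $\d_2^2$ is that of Carrillo, Choi and Tse \cite{CCT19}. The determinant estimate is of the same kind as Krylov's estimate \cite{Kry80} and Serre's compensated integrability \cite{Ser18}, whose proof also uses optimal transport. Replacing the Poisson equation by a Monge--Amp\`ere equation appears in \cite{BL04}, and the linearization of $\d_2$ in \cite{OtV00}. The identification of local equilibria follows classical lines \cite{Lan77,OV91,Pre75,Uch00}, and we give a direct proof adapted to our setting.

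\subsection{Main assumption and results}
Throughout the paper we assume:
\begin{enumerate}
\item[($\mathbf A_V$)] $V\in C_c^\infty(\R^d)$ is radial and nonincreasing in $|z|$, and $V(0)>0$.
\end{enumerate}
We fix $R\ge1$ with $\supp V\subset B_R$. The assumption is preserved when $V$ is multiplied by a positive constant or dilated, so the temperature and the mean density are arbitrary. The invariant measure of \eqref{eq:langevin} is the probability measure $\mathfrak m_N\propto e^{-H(\bx)-|\bv|^2/2}\,d\bx\,d\bv$. We denote its $\bx$-marginal by $\mathfrak m_N^x$.

We extend $P$ to an odd function on $\R$. It has quadratic growth by Lemma~\ref{lem:P}.

\begin{definition}\label{def:solution}
A function $\rho\in L^3((0,T)\times\T^d)$ is a weak solution of \eqref{eq:limit} with initial datum $\rho_0$ if $\rho-1\in C([0,T];\dot H^{-1}(\T^d))$, $\rho|_{t=0}=\rho_0$, and \eqref{eq:limit} holds in the sense of distributions.
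\end{definition}

Each probability density $\rho_0\in L^2(\T^d)$ has exactly one weak solution; see Proposition~\ref{prop:wellposed}. Our first result concerns the Langevin system.

\begin{theorem}\label{thm:langevin}
Let $d\ge1$ and $\gamma_N/N^{1/4}\to\infty$. Let $\rho_0\in L^2(\T^d)$ be a probability density, and suppose that the initial data of \eqref{eq:langevin} satisfy
\[
\sup_N\frac1N\,\Ent\bigl(\Law(\bx(0),\bv(0))\,\big|\,\mathfrak m_N\bigr)<\infty\,,\qquad \lim_{N\to\infty}\E\,\d_2(\mu_0^N,\rho_0)=0\,.
\]
Then the weak solution $\rho_t$ of \eqref{eq:limit} is a probability density for every $t\in[0,T]$, and
\[
\lim_{N\to\infty}\,\sup_{t\in[0,T]}\E\,\d_2(\mu^N_t,\rho_t)=0\,.
\]
In particular, this holds for every fixed microscopic friction $\kappa>0$ when $d\le3$.
\end{theorem}

The second result concerns Brownian particles, in any dimension.

\begin{theorem}\label{thm:brownian}
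Let $d\ge1$, let $\rho_0\in L^2(\T^d)$ be a probability density, and suppose that the initial data of \eqref{eq:brownian} satisfy
\[
\sup_N\frac1N\,\Ent\bigl(\Law(\bx(0))\,\big|\,\mathfrak m^x_N\bigr)<\infty\,,\qquad \lim_{N\to\infty}\E\,\d_2(\mu_0^N,\rho_0)=0\,.
\]
Then $\sup_{t\in[0,T]}\E\,\d_2(\mu^N_t,\rho_t)\to0$, where $\rho$ is the weak solution of \eqref{eq:limit}.
\end{theorem}

\begin{remark}
The hypotheses hold for independent particles whose common law has spatial density $\rho_0\in L^2$ and finite entropy relative to $dx$ times the standard Gaussian. Indeed, $\int e^{-H}d\bx\le1$ and $\E H\le\frac N2\|V\|_{L^1}\|\rho_0\|_{L^2}^2$. Such data are not in local equilibrium. They are therefore outside the scope of the relative entropy method, even at low density.
\end{remark}

\begin{remark}
We do not obtain a rate of convergence, and we do not treat singular or partly attractive potentials. For $d\ge4$, Theorem~\ref{thm:langevin} requires $\kappa\gg N^{1/4-1/d}$, so fixed friction is not covered. The restriction on $\gamma_N$ comes only from Lemma~\ref{lem:balance}.
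\end{remark}

\subsubsection*{Outline of the paper}
Section~\ref{sec:IS} contains the entropy bounds and the intermediate system. The Wasserstein inequality is proved in Section~\ref{sec:EVI}, and the uniform integrability of the stress in Section~\ref{sec:UI}. Section~\ref{sec:LE} identifies the stress with the pressure. Theorems~\ref{thm:langevin} and~\ref{thm:brownian} are proved in Sections~\ref{sec:langevin} and~\ref{sec:brownian}. Appendix~\ref{app} collects the facts we need about $P$ and about \eqref{eq:limit}.

\section{An intermediate system}\label{sec:IS}

In Sections~\ref{sec:IS}--\ref{sec:LE} we work under the hypotheses of Theorem~\ref{thm:langevin}, with $N$ so large that $\gamma\ge N^{1/4}$. We assume in addition that
\begin{align}\label{eq:bounded}
\Law(\bx(0),\bv(0))\le e^{C_0N}\mathfrak m_N
\end{align}
for some constant $C_0$. This extra assumption is removed in Section~\ref{sec:langevin}.

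\subsection{Entropy and moment bounds}
We count the neighbours of a particle with a smooth weight. Set
\[
\zeta_{ij}:=\sum_{k\in\Z^d}e^{-\sqrt{1+|z_{ij}+k/\e|^2}}\quad(j\ne i)\,,\qquad n_i:=1+\sum_{j\ne i}\zeta_{ij}\,,\qquad \zeta_{ii}:=n_i\,.
\]
For all $i,j$ and every $r>0$,
\begin{align}\label{eq:zeta}
\zeta_{ij}=\zeta_{ji}\,,\qquad \sum_j\zeta_{ij}\le 2n_i\,,\qquad \e|\nabla_jn_i|\le\zeta_{ij}\,,\qquad \mathbf 1_{\{|z_{ij}|\le r\}}\le C_r\zeta_{ij}\,.
\end{align}

\begin{lemma}\label{lem:apriori}
The following statements hold.
\begin{enumerate}[label=(\roman*)]
\item For every configuration, $\sum_in_i\le C(H+N)$ and $\max_in_i\le C(H+N)^{1/2}$.
\item At every time, $\E(H+|\bv|^2)^k\le C_kN^k$ for all $k\ge1$, and $\bbP(H>CN)\le e^{-N}$.
\item There is a function $\mathcal D$ with $\int_0^T\mathcal D(t)\,dt\le C_0N/\gamma^2$ and the following property. For almost every $t$, one can construct a standard Gaussian vector $\tv\in\R^{dN}$, independent of $\bx(t)$, such that $\E|\bv(t)-\tv|^2\le\mathcal D(t)$.
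\end{enumerate}
\end{lemma}

\begin{proof}
(i) Partition $\T^d$ into congruent cubes $\square$ with side comparable to $\e$, so small that $V(z_{ij})\ge V(0)/2$ for two particles in the same cube. Let $N_\square$ be the occupation numbers. Since $V\ge0$, we have $\sum_\square N_\square^2\le N+4H/V(0)$. The weight is summable over cubes, uniformly in $N$. Hence $\sum_in_i\le C\sum_\square N_\square^2$ and $n_i\le C\max_\square N_\square$.

(ii) As $\mathfrak m_N$ is invariant, \eqref{eq:bounded} holds at all times. Jensen's inequality gives $\int e^{-H}d\bx\ge e^{-N\|V\|_{L^1}/2}$, and so $\int e^{(H+|\bv|^2)/4}\,d\mathfrak m_N\le e^{CN}$. Thus $\bbP(H+|\bv|^2>s)\le e^{CN-s/4}$ for all $s>0$, which implies both claims.

(iii) Let $h_t$ be the density of the law at time $t$ with respect to $\mathfrak m_N$, and set $\mathcal D(t):=\int|\nabla_{\bv}h_t|^2/h_t\,d\mathfrak m_N$. The Hamiltonian part of the generator is antisymmetric in $L^2(\mathfrak m_N)$, so the standard entropy production inequality reads
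\[
\gamma^2\int_0^T\mathcal D(t)\,dt\le\int h_0\log h_0\,d\mathfrak m_N\le C_0N\,.
\]
Now $\mathcal D(t)$ is the expected Fisher information, relative to the standard Gaussian, of the conditional law of $\bv(t)$ given $\bx(t)$. By the Gaussian logarithmic Sobolev and transport inequalities \cite{Gro75,Tal96}, this Fisher information bounds the squared $2$-Wasserstein distance to the Gaussian. We choose an optimal coupling measurably in $\bx$ \cite[Corollary~5.22]{Vil09}. The resulting $\tv$ is standard Gaussian conditionally on $\bx(t)$, hence independent of it.
\end{proof}

\subsection{The coarse-graining map}
The map $\Gamma^\gamma(\bx,\bv):=\bx+\bv/\gamma$ removes all factors of $\gamma$ from the dynamics:
\begin{align}\label{eq:kramers}
d\Gamma^\gamma(\bx,\bv)=-\nabla H(\bx)\,dt+\sqrt2\,dB\,.
\end{align}
The displacement $v_i/\gamma$ need not be small compared with the interaction range. For this reason we do not compose an observable $\Psi(\bx)$ with $\Gamma^\gamma$, but use the first-order expansion of that composition,
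\[
\overline\Psi(\bx,\bv):=\Psi(\bx)+\gamma^{-1}\,\bv\cdot\nabla\Psi(\bx)\,.
\]
For every $C^1$ vector field $\xi:\T^{dN}\to\R^{dN}$, It\^o's formula gives
\begin{align}\label{eq:ito-xi}
\gamma^{-1}d(\xi\cdot\bv)=\bigl(\bv\cdot D\xi\,\bv-\xi\cdot\nabla H-\gamma\,\xi\cdot\bv\bigr)\,dt+\sqrt2\,\xi\cdot dB\,.
\end{align}
Take $\xi=\nabla\Psi$ with $\Psi\in C^2$, and add $d\Psi=\gamma\,\bv\cdot\nabla\Psi\,dt$. The cancellation in \eqref{eq:kramers} persists:
\begin{align}\label{eq:ito-psi}
d\overline\Psi=\bigl(\bv\cdot D^2\Psi\,\bv-\nabla H\cdot\nabla\Psi\bigr)\,dt+\sqrt2\,\nabla\Psi\cdot dB\,.
\end{align}

For microscopic vector fields, \eqref{eq:ito-xi} yields an approximate version of the integration by parts formula satisfied by $\mathfrak m_N^x$.

\begin{lemma}[Force balance]\label{lem:balance}
Let $\xi=(\xi_1,\dots,\xi_N)$ be a $C^1$ vector field on $\T^{dN}$ such that
\begin{align}\label{eq:admissible}
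|\xi_i|\le C_\xi\,\e\sqrt{n_i}\,,\qquad |\nabla_j\xi_i|\le C_\xi\,\zeta_{ij}\qquad\text{for all $i,j$}\,.
\end{align}
Then
\[
\frac1N\left|\int_0^T\E\bigl[\xi\cdot\nabla H-\dv\xi\bigr]\,dt\right|\le C\,C_\xi\Bigl(\e+\frac{N^{1/4}}{\gamma}\Bigr).
\]
\end{lemma}

\begin{proof}
We may assume $C_\xi=1$. Write $A=D\xi$. By \eqref{eq:ito-xi},
\[
\int_0^T\E\bigl[\xi\cdot\nabla H-\dv\xi\bigr]\,dt=\int_0^T\E\bigl[\bv\cdot A\bv-\tr A\bigr]\,dt-\gamma\int_0^T\E[\xi\cdot\bv]\,dt-\gamma^{-1}\E[\xi\cdot\bv]\Big|_0^T\,.
\]
We use Lemma~\ref{lem:apriori} throughout. Since $\E|\xi|^2\le C\e^2N$, the last term is at most $C\e N$. Since $\E[\xi\cdot\tv]=0$, we have $|\E[\xi\cdot\bv]|\le C\e\sqrt{N\mathcal D(t)}$, so the middle term is also at most $C\e N$.

For the first term, $\E[\tv\cdot A\tv]=\E\tr A$ and
\[
\bv\cdot A\bv-\tv\cdot A\tv=(\bv-\tv)\cdot(A+A^\top)\tv+(\bv-\tv)\cdot A(\bv-\tv)\,.
\]
By \eqref{eq:zeta}, \eqref{eq:admissible} and Schur's test,
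\[
\|A\|_{\rm HS}^2\le C\sum_in_i^2\le C(H+N)^{3/2}\,,\qquad \|A\|_{\rm op}\le C\max_in_i\le C(H+N)^{1/2}\,.
\]
Hence $\E|(A+A^\top)\tv|^2\le CN^{3/2}$. Moreover, $\|A\|_{\rm op}\le C\sqrt N$ outside an event of probability at most $e^{-N}$, and $\|A\|_{\rm op}\le CN$ always. As $\E|\bv-\tv|^4\le CN^2$, we find
\[
\bigl|\E[\bv\cdot A\bv-\tr A]\bigr|\le CN^{3/4}\sqrt{\mathcal D(t)}+C\sqrt N\,\mathcal D(t)+CN^2e^{-N/2}\,.
\]
Integrating in time and using $\gamma\ge N^{1/4}$ completes the proof.
\end{proof}

\subsection{The intermediate system}
Fix an even function $0\le\omega\in C_c^\infty(B_2)$ with integral one and $\omega\ge c$ on $\overline{B_1}$. For $\ell\ge1$, let $\omega_\ell(x):=(\e\ell)^{-d}\omega(x/(\e\ell))$. We define the density, the current, and the kinetic and interaction stresses at scale $\ell$ by
\begin{gather*}
\varrho:=\frac1N\sum_i\omega_\ell(\cdot-x_i)\,,\qquad \jmath:=\frac1N\sum_i\omega_\ell(\cdot-x_i)\,v_i\,,\qquad \sfK:=\frac1N\sum_i\omega_\ell(\cdot-x_i)\,v_i\otimes v_i\,,\\
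\sfS:=\frac1{2N}\sum_{i\ne j}w(z_{ij})\,z_{ij}\otimes z_{ij}\int_0^1\omega_\ell(\cdot-x_j-s\e z_{ij})\,ds\,.
\end{gather*}
Repulsion means that $\sfS\ge0$ as a symmetric matrix. Since $-\nabla_iH=\e^{-1}\sum_jw(z_{ij})z_{ij}$, symmetrizing in $i,j$ gives, for every smooth vector field $g$ on $\T^d$,
\begin{align}\label{eq:virial}
-\frac1N\sum_i\nabla_iH\cdot(g\star\omega_\ell)(x_i)=\intt Dg:\sfS\,dx\,.
\end{align}
By \eqref{eq:ito-psi} and \eqref{eq:virial}, the coarse-grained density $\bar\varrho:=\varrho-\gamma^{-1}\dv\jmath$ solves
\[
d\bar\varrho=\dv\dv(\sfK+\sfS)\,dt-\frac{\sqrt2}{N}\sum_i\nabla\omega_\ell(\cdot-x_i)\cdot dB_i\,.
\]
This is our intermediate system. We also set $\hat\varrho(x):=\ell^{-d}\,\#\{i:|x_i-x|\le(2\ell+R)\e\}$, so that $\varrho\le C\hat\varrho$.

\begin{lemma}\label{lem:fields}
Uniformly in $\ell\ge1$ and $t\in[0,T]$,
\[
\E\|\hat\varrho_t\|_{L^2}^2+\E\intt\tr(\sfK_t+\sfS_t)\,dx\le C\,.
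\]
Moreover,
\[
\|\sfK-\varrho\Id\|_{L^1(\bbM)}+\Bigl\|\frac{|\jmath|^2}{1+\varrho}\Bigr\|_{L^1(\bbM)}\le C\bigl(\gamma^{-1}+\ell^{-d/2}\bigr)\,.
\]
\end{lemma}

\begin{proof}
Let $\varrho^1$ be the density at scale $\ell=1$. By \eqref{eq:zeta}, $\|\varrho^1\|_{L^2}^2\le\frac CN\sum_in_i$. The function $\hat\varrho$ is bounded by a constant times the average of $\varrho^1$ over balls of radius $(2\ell+R+2)\e$, so $\|\hat\varrho\|_{L^2}\le C\|\varrho^1\|_{L^2}$. Also $\int\tr(\sfK+\sfS)\,dx\le\frac CN(|\bv|^2+\sum_in_i)$. The first claim now follows from Lemma~\ref{lem:apriori}.

Let $\tilde\jmath$ and $\tilde\sfK$ be defined with $\tv$ in place of $\bv$. By the Cauchy--Schwarz inequality,
\[
\intt|\sfK-\tilde\sfK|\,dx\le\frac1N|\bv-\tv|\,(|\bv|+|\tv|)\,,\qquad \intt\frac{|\jmath-\tilde\jmath|^2}{1+\varrho}\,dx\le\frac1N|\bv-\tv|^2\,.
\]
The $\tilde v_i$ are independent given $\bx$, and $\omega_\ell/N\le C\ell^{-d}$. Hence $\E\bigl[|\tilde\sfK-\varrho\Id|^2+|\tilde\jmath|^2\,\big|\,\bx\bigr]\le C\ell^{-d}\varrho$. The second claim follows from Lemma~\ref{lem:apriori}(ii)--(iii) and $\int\varrho\,dx=1$.
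\end{proof}

\section{Wasserstein stability estimates}\label{sec:EVI}

In this section we fix $\nu\in C^\infty(\T^d)$ with integral one, not necessarily nonnegative. We also fix $b\ge\|\nu\|_{L^\infty}$, so that $b\ge1$, and $\lambda\ge2b$. For $\mu\in\calP(\T^d)$, set
\[
\calW_\lambda(\mu):=\tfrac12\,\d_2^2(\lambda+\mu,\lambda+\nu)\,,
\]
where $\lambda$ stands for $\lambda$ times Lebesgue measure. This is a continuous function on $\calP(\T^d)$.

\subsection{Transport with a uniform background}

\begin{lemma}\label{lem:linearize}
We have $\calW_\lambda(\mu)\le Cb$ for all $\mu\in\calP(\T^d)$. If $\mu$ has a density in $L^2$, then
\[
\lambda\calW_\lambda(\mu)\le\|\mu-\nu\|_{-1}^2\qquad\text{and}\qquad\lim_{\lambda\to\infty}\lambda\calW_\lambda(\mu)=\tfrac12\|\mu-\nu\|_{-1}^2\,.
\]
\end{lemma}

\begin{proof}
For the first bound, leave the common mass $\lambda-b$ in place and move the remaining mass $1+b$ arbitrarily.

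Write $W=\d_2(\lambda+\mu,\lambda+\nu)$. The linear interpolation between the two measures has density at least $\lambda-b$, and is driven by the flux $\nabla\Delta^{-1}(\mu-\nu)$. The Benamou--Brenier formula therefore gives $W^2\le(\lambda-b)^{-1}\|\mu-\nu\|_{-1}^2$. Conversely, Taylor's formula along an optimal plan gives, for smooth $g$,
\[
\intt g\,(\mu-\nu)\,dx\le W\sqrt{\lambda+b}\,\|\nabla g\|_{L^2}+\tfrac12\|D^2g\|_{L^\infty}W^2\,.
\]
Let $\lambda\to\infty$ and then optimize over $g$.
\end{proof}

We recall the following consequence of \cite{Cor99} and of Caffarelli's regularity theory \cite{Caf92}.

\begin{proposition}\label{prop:OT}
Let $r,r'$ be smooth positive densities of equal mass on $\T^d$. Up to constants, there is a unique smooth periodic function $\phi$ such that $\sfT:=\mathrm{id}-\nabla\phi$ satisfies
\[
D\sfT=\Id-D^2\phi>0\,,\qquad r'(\sfT)\det D\sfT=r\,.
\]
The map $\sfT$ is optimal: $\d_2^2(r,r')=\int|\nabla\phi|^2r\,dx$. Moreover, $|\nabla\phi|\le\sqrt d/2$.
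\end{proposition}

We apply this with $r=\lambda+\varrho$ and $r'=\lambda+\nu$. The derivative of $\phi\mapsto r'(\sfT)\det D\sfT$ is the operator $-\dv(r(D\sfT)^{-1}\nabla\,\cdot\,)$, which is an isomorphism from $C^{2,\alpha}$ to $C^{0,\alpha}$ on functions of zero mean. By the implicit function theorem, $\phi$ depends smoothly on $\bx$. Hence $\Psi(\bx):=\calW_\lambda(\varrho)$ is a smooth function on $\T^{dN}$. By Lemma~\ref{lem:linearize} and $r\ge\lambda$,
\begin{align}\label{eq:displacement}
\|\nabla\phi\|_{L^2}^2\le Cb/\lambda\,.
\end{align}

\subsection{An evolution-variational-like inequality}
Define
\[
\Sigma:=\sfK-\frac{\jmath\otimes\jmath}{\lambda+\varrho}+\sfS\,.
\]
The Cauchy--Schwarz inequality gives $\jmath\otimes\jmath\le\varrho\,\sfK$, and so $\Sigma\ge\sfS\ge0$.

\begin{theorem}\label{thm:EVI-like}
For all $\ell\ge1$ and $0\le s<t\le T$,
\[
\E\calW_\lambda(\varrho_t)-\E\calW_\lambda(\varrho_s)\le\E\int_s^t\!\!\intt\left[\tr(\sfK+\sfS)-d\,(\det\Sigma)^{1/d}\Bigl(\frac{\lambda+\varrho}{\lambda+\nu\circ\sfT}\Bigr)^{1/d}\right]dx\,d\tau+\frac C\gamma\,.
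\]
\end{theorem}

\begin{proof}
Fix $(\bx,\bv)$. Let $r_\sigma=\lambda+\varrho_\sigma$, $\jmath_\sigma$ and $\sfK_\sigma$ be the fields of the configuration $(\bx+\sigma\bv,\bv)$, $\sigma\in\R$. They satisfy
\[
\partial_\sigma r_\sigma+\dv\jmath_\sigma=0\,,\qquad\partial_\sigma\jmath_\sigma+\dv\sfK_\sigma=0\,.
\]
Let $X_\sigma$ be the flow, lifted to $\R^d$, of the smooth field $\jmath_\sigma/r_\sigma$. It transports $r=r_0$ to $r_\sigma$, and
\[
r\dot X_0=\jmath\,,\qquad r\ddot X_0=-\dv\Bigl(\sfK-\frac{\jmath\otimes\jmath}{r}\Bigr).
\]
Using $(X_\sigma,\sfT)$ as a transport plan, we get
\[
\Psi(\bx+\sigma\bv)\le\frac12\intt|X_\sigma-\sfT|^2\,r\,dx\,,
\]
with equality at $\sigma=0$. Both sides are smooth in $\sigma$. Hence their first derivatives agree at $\sigma=0$, and their second derivatives are ordered there. As $X_0-\sfT=\nabla\phi$, this gives
\begin{align*}
\bv\cdot\nabla\Psi&=\intt\nabla\phi\cdot\jmath\,dx=\frac1N\sum_iv_i\cdot(\nabla\phi\star\omega_\ell)(x_i)\,,\\
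\bv\cdot D^2\Psi\,\bv&\le\intt\Bigl[\frac{|\jmath|^2}{r}+D^2\phi:\Bigl(\sfK-\frac{\jmath\otimes\jmath}{r}\Bigr)\Bigr]dx\,.
\end{align*}
The first identity holds for every $\bv$. Together with \eqref{eq:virial}, it yields $-\nabla H\cdot\nabla\Psi=\int D^2\phi:\sfS\,dx$. Since $D^2\phi=\Id-D\sfT$,
\[
\bv\cdot D^2\Psi\,\bv-\nabla H\cdot\nabla\Psi\le\intt\bigl[\tr(\sfK+\sfS)-D\sfT:\Sigma\bigr]\,dx\,.
\]
Both $D\sfT$ and $\Sigma$ are symmetric and nonnegative, so $D\sfT:\Sigma\ge d(\det D\sfT\,\det\Sigma)^{1/d}$. We insert the Monge--Amp\`ere equation of Proposition~\ref{prop:OT} and take expectations in \eqref{eq:ito-psi}. Finally,
\[
\E|\overline\Psi-\Psi|\le\frac{\sqrt d}{2\gamma N}\sum_i\E|v_i|\le\frac C\gamma\,.\qedhere
\]
\end{proof}

Choosing $\nu=1$, $b=1$, $\lambda=2$, and using Lemmas~\ref{lem:fields} and~\ref{lem:linearize} with $\det\Sigma\ge\det\sfS$, we obtain a gain of integrability.

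\begin{corollary}\label{cor:det}
For every $\ell\ge1$, we have $\|(\varrho\det\sfS)^{1/d}\|_{L^1(\bbM)}\le C$.
\end{corollary}

\section{Uniform-in-$N$ estimates for the stress}\label{sec:UI}

To each particle we attach the following sums over $j\ne i$:
\[
F_i:=\sum_j\nabla V(z_{ij})\,,\quad G_i:=\sum_jD^2V(z_{ij})\,,\quad W_i:=\sum_jw(z_{ij})\,,\quad S_i:=\sum_jw(z_{ij})\,z_{ij}\otimes z_{ij}\,.
\]
Thus $F_i=\e\nabla_iH$ and $G_i$ are the gradient and the Hessian of the potential felt by particle $i$, and $S_i$ is its stress. By \eqref{eq:zeta}, for all $i,j$,
\begin{align}\label{eq:FG}
\tr S_i\le R^2W_i\,,\qquad W_i+|G_i|\le Cn_i\,,\qquad \e|\nabla_jF_i|+\e|\nabla_jG_i|\le C\zeta_{ij}\,.
\end{align}
The aim of this section is to show that crowded particles carry little stress.

\begin{proposition}\label{prop:UI}
We have
\[
\lim_{M\to\infty}\limsup_{N\to\infty}\ \E\int_0^T\frac1N\sum_i\tr S_i\,\mathbf 1_{\{n_i\ge M\}}\,dt=0\,.
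\]
\end{proposition}

The first step is deterministic. It shows that the potential is concave in any direction in which the stress is much smaller than $W_i^2/n_i$.

\begin{lemma}\label{lem:ridge}
There is $C_*>0$ such that, for every unit vector $a$ and every $i$,
\[
-a\cdot G_ia\ge W_i-C_*\sqrt{n_i\;a\cdot S_ia}\,.
\]
\end{lemma}

\begin{proof}
Let $U(r):=V(re_1)$ for $r\in\R$. Then $w(z)=\tilde w(|z|)$, where $\tilde w(r)=-U'(r)/r=-\int_0^1U''(sr)\,ds$ is smooth, nonnegative and compactly supported. For all $h\in\R$,
\[
0\le\tilde w(r+h)\le\tilde w(r)+h\tilde w'(r)+\tfrac12h^2\|\tilde w''\|_{L^\infty}\,,
\]
and therefore $|\tilde w'|^2\le C\tilde w$. For $z\ne0$, and by continuity also for $z=0$,
\[
-a\cdot D^2V(z)a=w(z)+\tilde w'(|z|)\frac{(a\cdot z)^2}{|z|}\ge w(z)-C\sqrt{w(z)}\,|a\cdot z|\,.
\]
Sum over the at most $Cn_i$ indices $j$ with $|z_{ij}|\le R$, and apply the Cauchy--Schwarz inequality.
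\end{proof}

Below, $\theta\in(0,1)$ and $M\ge1$, and constants with a subscript $\theta$ do not depend on $M$. The next lemma bounds the time that crowded particles spend in unstable positions.

\begin{lemma}\label{lem:unstable}
For every unit vector $a$,
\[
\limsup_{N\to\infty}\ \E\int_0^T\frac1N\sum_in_i\,\mathbf 1_{\{-a\cdot G_ia\ge\theta n_i/4,\ n_i\ge M\}}\,dt\le C_\theta M^{-1/2}\,.
\]
\end{lemma}

\begin{proof}
Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty)$. Set
\[
k_i:=-\frac{a\cdot G_ia}{n_i}\,,\qquad q_i:=\frac{a\cdot F_i}{\sqrt{n_i}}\,,\qquad \chi_i:=\chi\Bigl(\frac{4k_i}\theta\Bigr)\chi\Bigl(\frac{n_i}M\Bigr)\,,\qquad \xi_i:=\e\,\chi_i\sqrt{n_i}\,\arctan(q_i)\,a\,.
\]
By \eqref{eq:zeta} and \eqref{eq:FG}, $\e|\nabla_j\chi_i|\le C_\theta\zeta_{ij}/n_i$. Moreover,
\[
\nabla_j\bigl(\sqrt{n_i}\arctan q_i\bigr)=\frac{\nabla_j(a\cdot F_i)}{1+q_i^2}+\frac{\nabla_jn_i}{2\sqrt{n_i}}\Bigl(\arctan q_i-\frac{q_i}{1+q_i^2}\Bigr).
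\]
Consequently,
\[
\Bigl|\nabla_j\xi_i-\chi_i\,\frac{a\otimes\e\nabla_j(a\cdot F_i)}{1+q_i^2}\Bigr|\le C_\theta\frac{\zeta_{ij}}{\sqrt{n_i}}\,\mathbf 1_{\{n_i\ge M/2\}}\,.
\]
In particular, $\xi$ satisfies \eqref{eq:admissible} with $C_\xi=C_\theta$. For $j=i$ we have $\e\nabla_i(a\cdot F_i)=G_ia$ and $\zeta_{ii}=n_i$, so
\[
\xi_i\cdot\nabla_iH-\dv_i\xi_i\ge\chi_in_i\Bigl(q_i\arctan q_i+\frac{k_i}{1+q_i^2}\Bigr)-C_\theta M^{-1/2}n_i\,.
\]
We have $q\arctan q\ge q^2/(1+q^2)$, and $k_i\ge\theta/8$ wherever $\chi_i\ne0$. The bracket is therefore at least $\theta/8$ there. Sum over $i$ and apply Lemma~\ref{lem:balance}, together with $\E\sum_in_i\le CN$ and $N^{1/4}/\gamma\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:UI}]
Let $\delta:=(\theta/2C_*)^2$. We divide the particles with $n_i\ge M$ into three classes:
\[
I_1:=\{W_i\le\theta n_i\}\,,\qquad I_2:=\{W_i>\theta n_i,\ S_i\ge\delta n_i\Id\}\,,\qquad I_3:=\text{the remaining ones}\,.
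\]
By \eqref{eq:FG}, the class $I_1$ contributes at most $C\theta$. For $I_2$ and $I_3$ we use $\tr S_i\le Cn_i$.

If $i\in I_3$, then $a\cdot S_ia<\delta n_i$ for some unit vector $a$, and Lemma~\ref{lem:ridge} gives $-a\cdot G_ia\ge\theta n_i/2$. Since $|G_i|\le Cn_i$, we have $-a'\cdot G_ia'\ge\theta n_i/4$ for some $a'$ in a finite set of unit vectors depending only on $\theta$. By Lemma~\ref{lem:unstable}, the class $I_3$ contributes at most $C_\theta M^{-1/2}$ in the limit.

For $I_2$ we use the fields at scale $\ell=2R$. Then $\omega_\ell/N\ge c$ on the closed ball of radius $2R\e$. If $|x-x_i|\le R\e$, every segment joining $x_i$ to a particle it interacts with lies within distance $2R\e$ of $x$. Hence
\[
\sfS(x)\ge c\sum_{i:\,|x-x_i|\le R\e}S_i\ge c\,\delta\Bigl(\sum_{i\in I_2:\,|x-x_i|\le R\e}n_i\Bigr)\Id\,.
\]
If the last sum is not empty, one of its indices has at least $W_i/\|w\|_{L^\infty}\ge c\theta M$ neighbours within distance $R\e$, so $\varrho(x)\ge c\theta M$. Integrating in $x$ and using $\e^d=1/N$, we obtain
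\[
\intt(\varrho\det\sfS)^{1/d}\,dx\ge c_\theta M^{1/d}\,\frac1N\sum_{i\in I_2}n_i\,.
\]
By Corollary~\ref{cor:det}, the class $I_2$ contributes at most $C_\theta M^{-1/d}$. We conclude by letting $M\to\infty$ and then $\theta\to0$.
\end{proof}

\section{Local equilibrium}\label{sec:LE}

This section identifies the stress. We write
\[
p:=\varrho+\tfrac1d\tr\sfS\ge0
\]
for the empirical pressure at scale $\ell$.

\begin{proposition}\label{prop:LE}
Every sequence $N\to\infty$ has a subsequence, and scales $\ell_N\to\infty$ with $\e\ell_N\to0$, along which the fields at scale $\ell_N$ satisfy:
\begin{enumerate}[label=(\roman*)]
\item $\lim_{M\to\infty}\limsup_N\|(p-M)_+\|_{L^1(\bbM)}=0$;
\item $p-P(\varrho)\to0$ in $\bbM$-measure;
\item $\|\Sigma-p\Id\|_{L^1(\bbM)}+\bigl\||\jmath|^2/(\lambda+\varrho)\bigr\|_{L^1(\bbM)}\to0$ for every fixed $\lambda\ge1$.
\end{enumerate}
\end{proposition}

Let $\mathcal X$ be the space of locally finite counting measures on $\R^d$, with the vague topology. Sums over $y\in\eta$ count atoms with multiplicity. The configuration seen from $x\in\T^d$ is
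\[
\eta^x:=\sum_i\sum_{k\in\Z^d}\delta_{y_i^x+k/\e}\,,\qquad y_i^x:=\frac{x_i-x}\e\,.
\]
Let $\bbQ_N$ be its law under $\bbM/T$. This law is translation invariant. By Lemma~\ref{lem:fields}, $\int\eta(B)^2\,d\bbQ_N\le C_B$ for every bounded open set $B$. Hence a subsequence converges weakly to a translation invariant law $\bbQ$ with the same bounds.

\begin{lemma}\label{lem:gibbs}
Let $B$ be an open cube. Under $\bbQ$, condition on $n=\eta(B)$ and $\eta'=\eta|_{B^c}$, and list the points of $\eta$ in $B$ in uniformly random order. Their law on $B^n$ has density proportional to $e^{-H_B}$, where
\[
H_B(\by):=H^0(\by)+\sum_{k=1}^n(V\star\eta')(y_k)\,.
\]
\end{lemma}

\begin{proof}
Fix $g\in C_c^\infty(\R^d)$, and $0\le\varphi_0\in C_c^\infty(\R^d)$ with $\varphi_0\ge1$ on $\supp g+B_R$. Consider functions
\[
\Phi(\eta)=f\bigl(\langle\varphi_0,\eta\rangle,\dots,\langle\varphi_m,\eta\rangle\bigr)\,,\qquad f\in C_c^\infty(\R^{m+1})\,,\quad\varphi_1,\dots,\varphi_m\in C_c^\infty(\R^d)\,.
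\]
For a unit vector $a$, set
\[
\xi_i:=\e N\,a\intt g(y_i^x)\,\Phi(\eta^x-\delta_{y_i^x})\,dx\,.
\]
The integrand vanishes outside a set of volume $C/N$. On that set, the factor $\Phi$ does not depend on $x_i$, and it depends on $x_j$ only if $|z_{ij}|\le C$. Thus \eqref{eq:admissible} holds. Using $\nabla V(0)=0$, we compute
\[
\frac1N(\dv\xi-\xi\cdot\nabla H)=a\cdot\intt\mathcal O(\eta^x)\,dx\,,\qquad \mathcal O(\eta):=\sum_{y\in\eta}\bigl[\nabla g-g\,(\nabla V\star\eta)\bigr](y)\,\Phi(\eta-\delta_y)\,.
\]
The function $\mathcal O$ is continuous on $\mathcal X$. It is bounded, because it vanishes when $\eta(\supp g+B_R)$ is large. Lemma~\ref{lem:balance} therefore gives
\begin{align}\label{eq:ibp}
\int_{\mathcal X}\sum_{y\in\eta}\bigl[\nabla g-g\,(\nabla V\star\eta)\bigr](y)\,\Phi(\eta-\delta_y)\,\bbQ(d\eta)=0\,.
\end{align}
By the second moment bound, the left-hand side is the integral of $\Phi$ against a finite vector measure. Our functions $\Phi$ are closed under products, generate the Borel $\sigma$-field, and approximate the constant $1$ boundedly. By the monotone class theorem, \eqref{eq:ibp} holds for all bounded measurable $\Phi$.

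Now fix $n\ge1$, functions $g_1,\dots,g_n\in C_c^\infty(B)$, and a bounded measurable $\Phi_1$. In \eqref{eq:ibp} take $g=g_1$ and
\[
\Phi(\eta)=\mathbf 1_{\{\eta(B)=n-1\}}\,\Phi_1(\eta|_{B^c})\sum g_2(y_2)\cdots g_n(y_n)\,,
\]
where the sum runs over all orderings of the points of $\eta$ in $B$. Let $\pi$ be the conditional law in the statement. As $\Phi_1$ is arbitrary, we obtain almost surely
\[
\int_{B^n}(\nabla_1-\nabla_1H_B)(g_1\otimes\dots\otimes g_n)\,d\pi=0\,.
\]
Using a countable dense family of test functions and the symmetry of $\pi$, we conclude that almost surely $\nabla(e^{H_B}\pi)=0$ in distributions on $B^n$. Hence $e^{H_B}\pi$ is a multiple of Lebesgue measure.
\end{proof}

We use the mean ergodic theorem in the following form \cite[Section~12.2]{DV08}. Let $\mathbf M$ be a random measure which depends on $\eta$ covariantly under translations and has finite intensity. Then there is an invariant random variable $\overline M$ such that
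\[
\ell^{-d}\int f(y/\ell)\,\mathbf M(dy)\longrightarrow\overline M\int f\,dy\qquad\text{in $L^1(\bbQ)$ as $\ell\to\infty$}\,,
\]
whenever $f$ is the indicator of a cube. By approximation, the same holds for $f\in C_c(\R^d)$. We apply this to $\eta$, to $\eta(B_{2R}(y))\,\eta(dy)$, and to the matrix-valued measure
\[
\mathbf S:=\frac12\sum_{y,y'\in\eta}w(y-y')\,(y-y')\otimes(y-y')\int_0^1\delta_{y'+s(y-y')}\,ds\,.
\]
We denote the three limits by $\rho_*$, $n_*$ and $\sfS_*$.

\begin{lemma}[Virial theorem]\label{lem:virial}
We have $\rho_*\Id+\sfS_*=P(\rho_*)\Id$, $\bbQ$-almost surely.
\end{lemma}

\begin{proof}
Let $B=(0,L)^d$ and $B^-=(R,L-R)^d$, and let $n$, $\eta'$, $\by$ be as in Lemma~\ref{lem:gibbs}. Fix a matrix $A$ with $|A|\le1/2$, and set $J=\det(\Id+A)$. Since $V\star\eta'$ is nonnegative and vanishes on $B^-$, Lemma~\ref{lem:gibbs} and a linear change of variables give
\[
\E_\bbQ\Bigl[e^{H^0(\by)-H^0((\Id+A)\by)}\,\Big|\,n,\eta'\Bigr]\le\frac{J^{-n}Z_n((\Id+A)B)}{Z_n(B^-)}\,.
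\]
By Markov's inequality, with probability at least $1-1/L$,
\begin{align}\label{eq:markov}
H^0(\by)-H^0((\Id+A)\by)\le-n\log J+\log Z_n((\Id+A)B)-\log Z_n(B^-)+\log L\,.
\end{align}
Taylor's formula gives $V(z)-V(z+Az)\ge w(z)\,z\cdot Az-C|A|^2\mathbf 1_{\{|z|<2R\}}$. The sum of $w(z)\,z\otimes z$ over the pairs in $B$ differs from $\mathbf S(B)$ only through pairs near $\partial B$, whose expected number is $O(L^{d-1})$.

Divide \eqref{eq:markov} by $L^d$ and let $L\to\infty$ along a sequence for which \eqref{eq:markov} eventually holds and the ergodic averages converge, almost surely. The thermodynamic limit \eqref{eq:thermo} yields
\[
A:\sfS_*-C|A|^2n_*\le-\rho_*\log J-J\psi(\rho_*/J)+\psi(\rho_*)\qquad\text{almost surely}\,.
\]
As $A\to0$, the right-hand side equals $(P(\rho_*)-\rho_*)\tr A+o(|A|)$. This is also true if $\rho_*=0$, when it vanishes. Take $A=\pm A_0/k$, with $A_0$ in a basis of matrices, and let $k\to\infty$.
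\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LE}]
For fixed $\ell$, the values $\varrho(x)$ and $\sfS(x)$ are the integrals of $\ell^{-d}\omega(\cdot/\ell)$ against $\eta^x$ and $\mathbf S(\eta^x)$. They are continuous functions of $\eta^x$. By the convergence $\bbQ_N\to\bbQ$, the ergodic theorem, Lemma~\ref{lem:virial} and the continuity of $P$,
\[
\lim_{\ell\to\infty}\lim_{N\to\infty}\bigl\|\,|\varrho\Id+\sfS-P(\varrho)\Id|\wedge1\bigr\|_{L^1(\bbM)}=0\,.
\]
We choose $\ell_N\to\infty$ so slowly that $\e\ell_N\to0$ and $\varrho\Id+\sfS-P(\varrho)\Id\to0$ in measure. Taking the trace gives (ii).

For (i), split the sum defining $\tr\sfS$ according to whether $n_i<M'$ or $n_i\ge M'$. The first part, together with $\varrho$, is at most $CM'\hat\varrho$, which is bounded in $L^2(\bbM)$ by Lemma~\ref{lem:fields}. The $L^1(\bbM)$ norm of the second part is one half of the quantity in Proposition~\ref{prop:UI}, with $M'$ in place of $M$. Letting $N\to\infty$, $M\to\infty$ and then $M'\to\infty$ proves (i).

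Finally, $\varrho\Id+\sfS-p\Id$ tends to zero in measure and is bounded by $Cp$. By (i), it tends to zero in $L^1(\bbM)$. Combining this with Lemma~\ref{lem:fields} gives (iii).
\end{proof}

\section{Hydrodynamic limit for Langevin particles}\label{sec:langevin}

Set $Q(s):=\int_0^sP(s')\,ds'$ and $\scrE(\rho):=\intt Q(\rho)\,dx$. The function $Q$ is convex and nonnegative. By Lemma~\ref{lem:P}, $c|s|^3-C\le Q(s)\le C(1+|s|^3)$. We continue to assume \eqref{eq:bounded} until the end of the section, and begin with compactness.

\begin{lemma}\label{lem:compact}
Along a subsequence, $\Law(\mu^N_t)$ converges weakly, uniformly in $t\in[0,T]$, to a continuous curve $\Pi_t\in\calP(\calP(\T^d))$. Moreover, $\int\|\mu\|_{L^2}^2\,\Pi_t(d\mu)\le C$ for all $t$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:ito-psi} to $\Psi=\langle g,\mu^N\rangle$. The drift is bounded by $C\|D^2g\|_{L^\infty}(|\bv|^2+\sum_in_i)/N$, and $|\nabla\Psi|^2\le\|\nabla g\|_{L^\infty}^2/N$. Hence
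\[
\E|\langle g,\mu^N_t-\mu^N_s\rangle|\le C\|g\|_{C^2}\bigl(|t-s|+\gamma^{-1}+N^{-1/2}\bigr)\,.
\]
Summing over Fourier modes, the same bound holds for the expectation of the metric $\sum_k2^{-|k|}|\hat\mu^N_t(k)-\hat\mu^N_s(k)|$, which induces the weak topology on the compact space $\calP(\T^d)$. The Arzel\`a--Ascoli theorem gives the convergence.

If $\e\ell\to0$, then $\d_2(\varrho_t,\mu^N_t)\le2\e\ell\to0$, so $\Law(\varrho_t)\to\Pi_t$ as well. The $L^2$ bound follows from Lemma~\ref{lem:fields} by lower semicontinuity.
\end{proof}

Let $m_t:=\int\mu\,\Pi_t(d\mu)\in L^2(\T^d)$ be the mean of $\Pi_t$.

\begin{proposition}\label{prop:EVI}
For every $\nu\in L^3(\T^d)$ with integral one and all $0\le s<t\le T$,
\begin{align}\label{eq:EVI}
\frac12\int\|\mu-\nu\|_{-1}^2\,(\Pi_t-\Pi_s)(d\mu)+\int_s^t\scrE(m_\tau)\,d\tau\le(t-s)\,\scrE(\nu)\,.
\end{align}
\end{proposition}

\begin{proof}
By mollification we may assume that $\nu$ is smooth. We pass to a further subsequence and take $\ell=\ell_N$ as in Proposition~\ref{prop:LE}. Let $b$ and $\lambda$ be as in Section~\ref{sec:EVI}, and write
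\[
\varrho^b:=\varrho\wedge b\,,\qquad J_b:=\frac{\lambda+\varrho^b}{\lambda+\nu\circ\sfT}\le3\,.
\]

\emph{Step 1: replacing the stress by the pressure.}
The eigenvalues of $\Sigma$ are nonnegative and lie within $|\Sigma-p\Id|$ of $p$. Hence $|(\det\Sigma)^{1/d}-p|\le|\Sigma-p\Id|$. The integrand in Theorem~\ref{thm:EVI-like} can only increase if $\lambda+\varrho$ is replaced by $\lambda+\varrho^b$ in the last factor. It is therefore at most
\[
d\,p\,\bigl(1-J_b^{1/d}\bigr)+C|\Sigma-p\Id|+\frac{|\jmath|^2}{\lambda+\varrho}\,.
\]
For fixed $\lambda$, the last two terms tend to zero in $L^1(\bbM)$ by Proposition~\ref{prop:LE}(iii).

\emph{Step 2: expansion in $\lambda$.}
Since $\varrho^b$ and $\nu$ take values in $[-b,b]$ and $\lambda\ge2b$, Taylor's formula gives
\[
d\lambda\bigl(1-J_b^{1/d}\bigr)\le\nu-\varrho^b+\mathsf e\,,\qquad\mathsf e:=|\nu\circ\sfT-\nu|+Cb^2/\lambda\,.
\]
We have $\mathsf e\le Cb$. By \eqref{eq:displacement}, $\|\mathsf e\|_{L^1(\bbM)}\le C_{\nu,b}\lambda^{-1/2}$. As $p\,\mathsf e\le M\mathsf e+Cb\,(p-M)_+$ for every $M$, Proposition~\ref{prop:LE}(i) shows that
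\[
\lim_{\lambda\to\infty}\limsup_N\|p\,\mathsf e\|_{L^1(\bbM)}=0\,.
\]

\emph{Step 3: monotonicity.}
Write
\[
p\,(\nu-\varrho^b)=P(\varrho^b)(\nu-\varrho^b)+\bigl(P(\varrho)-P(\varrho^b)\bigr)(\nu-\varrho^b)+\bigl(p-P(\varrho)\bigr)(\nu-\varrho^b)\,.
\]
By convexity, the first term is at most $Q(\nu)-Q(\varrho^b)$. The second is nonpositive, because it vanishes unless $\varrho^b=b\ge\nu$. The third tends to zero in measure. Thus the positive part of $p(\nu-\varrho^b)-Q(\nu)+Q(\varrho^b)$ tends to zero in measure. It is bounded by $2bp+Q(b)$, so by Proposition~\ref{prop:LE}(i) it tends to zero in $L^1(\bbM)$.

\emph{Step 4: passing to the limit.}
Multiply the inequality of Theorem~\ref{thm:EVI-like} by $\lambda$. Let $N\to\infty$, using $\E\calW_\lambda(\varrho_t)\to\int\calW_\lambda\,d\Pi_t$ and Fatou's lemma. Then let $\lambda\to\infty$, using Lemma~\ref{lem:linearize} and dominated convergence. Steps 1--3 give \eqref{eq:EVI} with $\scrE(m_\tau)$ replaced by
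\[
E_b(\tau):=\liminf_N\E\intt Q(\varrho_\tau\wedge b)\,dx\,.
\]
This quantity is nondecreasing in $b$. Let $Q^*$ be the Legendre transform of $Q$. For $g\in C(\T^d)$ we have $Q(\varrho^b)\ge g\varrho^b-Q^*(g)$, and $\E\int(\varrho_\tau-b)_+\,dx\le C/b$ by Lemma~\ref{lem:fields}. Hence
\[
\lim_{b\to\infty}E_b(\tau)\ge\sup_{g\in C(\T^d)}\intt\bigl(g\,m_\tau-Q^*(g)\bigr)\,dx=\scrE(m_\tau)\,.
\]
Monotone convergence completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:langevin}]
Assume first that \eqref{eq:bounded} holds, and let $\Pi$ be any limit given by Lemma~\ref{lem:compact}. Define
\[
D(t,s):=\frac12\int\|\mu-\rho_s\|_{-1}^2\,\Pi_t(d\mu)=\frac12\|m_t-\rho_s\|_{-1}^2+\frac12\int\|\mu-m_t\|_{-1}^2\,\Pi_t(d\mu)\,.
\]
The $L^2$ bound in Lemma~\ref{lem:compact} controls the high Fourier modes uniformly in $t$, so $D$ is continuous on $[0,T]^2$. Also $D(0,0)=0$. By Proposition~\ref{prop:EVI} with $\nu=1$, the function $t\mapsto\scrE(m_t)$ is integrable, and $m_t\in L^3$ for almost every $t$.

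Let $I=[t_0,t_0+h]\subset[0,T]$. We use \eqref{eq:EVI} with $\nu=\rho_s$, and \eqref{eq:EVI-limit} with $\nu=m_t$. For almost every $s$ and $t$, this gives
\begin{align*}
D(t_0+h,s)-D(t_0,s)&\le h\,\scrE(\rho_s)-\int_I\scrE(m_\tau)\,d\tau\,,\\
D(t,t_0+h)-D(t,t_0)&\le h\,\scrE(m_t)-\int_I\scrE(\rho_\tau)\,d\tau\,.
\end{align*}
Integrate these inequalities over $s\in I$ and $t\in I$ respectively, and add them. The right-hand sides cancel, and the left-hand sides sum to $\frac d{dt_0}\iint_{I\times I}D$. Thus $\iint_{I\times I}D$ is nonincreasing in $t_0$. Dividing by $h^2$ and letting $h\to0$, we find $D(t,t)\le D(0,0)=0$.

Therefore $\Pi_t=\delta_{\rho_t}$ for all $t$. In particular, $\rho_t$ is a probability density. Since the limit does not depend on the subsequence, $\sup_t\E\,\d_2(\mu^N_t,\rho_t)\to0$.

It remains to remove \eqref{eq:bounded}. Let $h_0$ be the initial density with respect to $\mathfrak m_N$. The entropy bound gives $\E(\log h_0)_+\le C_1N$, so the event $\{\log h_0>MN\}$ has probability at most $C_1/M$. For $M\ge2C_1$, condition the initial data on the complement of this event. The conditioned law is at most $2e^{MN}\mathfrak m_N$, and it still satisfies $\E\,\d_2(\mu_0^N,\rho_0)\to0$. The first part of the proof applies to it. As $\d_2\le\sqrt d/2$ on $\calP(\T^d)$, the original system satisfies
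\[
\limsup_{N\to\infty}\sup_{t\in[0,T]}\E\,\d_2(\mu^N_t,\rho_t)\le\frac{C_1\sqrt d}{2M}\,.
\]
Letting $M\to\infty$ completes the proof.
\end{proof}

\section{Hydrodynamic limit for Brownian particles}\label{sec:brownian}

Theorem~\ref{thm:langevin} puts no upper bound on $\gamma_N$. The Brownian case therefore follows from the overdamped limit at fixed $N$ \cite{Nel67}.

\begin{proof}[Proof of Theorem~\ref{thm:brownian}]
Let $\bx^\infty$ solve \eqref{eq:brownian}. Let $(\bx^\gamma,\bv^\gamma)$ solve \eqref{eq:langevin} with the same Brownian motions, the same initial positions, and independent standard Gaussian initial velocities. These data satisfy the hypotheses of Theorem~\ref{thm:langevin}. We lift both processes to $\R^{dN}$.

Duhamel's formula for $\bv^\gamma$ gives $\E|\bv^\gamma(t)|\le\sqrt{dN}+\|\nabla H\|_{L^\infty}$ for $\gamma\ge1$. By \eqref{eq:kramers},
\[
\bx^\gamma(t)-\bx^\infty(t)=\frac{\bv^\gamma(0)-\bv^\gamma(t)}\gamma-\int_0^t\bigl(\nabla H(\bx^\gamma)-\nabla H(\bx^\infty)\bigr)\,ds\,.
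\]
Gr\"onwall's lemma yields $\sup_{t\le T}\E|\bx^\gamma(t)-\bx^\infty(t)|\le L_N/\gamma$, where $L_N\ge1$ does not depend on $\gamma$. Choose $\gamma_N=NL_N$. The expected $\d_2$-distance between the two empirical measures is then at most $1/N$, uniformly on $[0,T]$, and Theorem~\ref{thm:langevin} applies.
\end{proof}

\appendix

\section{The pressure and well-posedness for the limiting equation}\label{app}

Under ($\mathbf A_V$), the potential is bounded, nonnegative, of finite range, and superstable. We use two classical results.

The first is the existence of the thermodynamic limit \cite{Fis64}, \cite[Section~3.4]{Rue69}. There is a convex continuous function $\psi$ on $[0,\infty)$, with $\psi(0)=0$, such that for every parallelepiped $\Lambda$ and every $\rho\ge0$,
\begin{align}\label{eq:thermo}
-\frac{\log Z_{n_L}(L\Lambda)}{|L\Lambda|}\to\psi(\rho)\qquad\text{whenever}\quad L\to\infty\,,\quad\frac{n_L}{|L\Lambda|}\to\rho\,.
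\end{align}
The second is the continuity of the pressure as a function of the density \cite{Rue70}, that is, $\psi\in C^1(0,\infty)$. We set $P(0)=0$.

\begin{lemma}\label{lem:P}
The function $P$ is continuous, nonnegative and nondecreasing on $[0,\infty)$, and
\[
c\rho^2-C\le P(\rho)\le C(\rho+\rho^2)\,.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be a large cube. The argument of Lemma~\ref{lem:apriori}(i) gives $H^0\ge(cn^2/|\Lambda|-Cn)_+$ on $\Lambda^n$. Combining this with Jensen's inequality and Stirling's formula, we get
\[
(c\rho^2-C\rho)_+\le\psi(\rho)-(\rho\log\rho-\rho)\le\tfrac12\|V\|_{L^1}\rho^2\,.
\]
By convexity, $P(\rho)=\sup_{s\ge0}(s\psi'(\rho)-\psi(s))$ for $\rho>0$, so $P$ is nonnegative and nondecreasing. Convexity also gives $P(\rho)\le\psi(2\rho)-2\psi(\rho)\le C(\rho+\rho^2)$, which implies continuity at $0$. Finally, $\psi(s)\le Cs^2$ gives $P(\rho)\ge c\,(\psi'(\rho))_+^2$, and $\psi'(\rho)\ge\psi(\rho)/\rho\ge c\rho-C$ for $\rho\ge1$.
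\end{proof}

\begin{proposition}\label{prop:wellposed}
For every probability density $\rho_0\in L^2(\T^d)$, equation \eqref{eq:limit} has a unique weak solution. For every $\nu\in L^3(\T^d)$ with integral one and all $0\le s<t\le T$, it satisfies
\begin{align}\label{eq:EVI-limit}
\frac12\|\rho_t-\nu\|_{-1}^2-\frac12\|\rho_s-\nu\|_{-1}^2\le\int_s^t\bigl(\scrE(\nu)-\scrE(\rho_\tau)\bigr)\,d\tau\,.
\end{align}
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the space of $L^3$ functions of zero mean, and consider the triple $\mathcal V\subset\dot H^{-1}\subset\mathcal V'$. Define $\mathcal A:\mathcal V\to\mathcal V'$ by $\langle\mathcal Au,g\rangle:=\int P(1+u)\,g\,dx$. By Lemma~\ref{lem:P}, this operator is monotone and continuous, and
\[
\|\mathcal Au\|_{\mathcal V'}\le C\bigl(1+\|u\|_{\mathcal V}^2\bigr)\,,\qquad\langle\mathcal Au,u\rangle\ge c\|u\|_{\mathcal V}^3-C\,.
\]
Under these conditions, the theorem of Lions on monotone evolution equations \cite[Chapter~2]{Lio69}, \cite[Chapter~4]{Bar10} provides a unique $u\in L^3(0,T;\mathcal V)\cap C([0,T];\dot H^{-1})$ with $u'+\mathcal Au=0$ in $L^{3/2}(0,T;\mathcal V')$ and $u(0)=\rho_0-1$. For $\rho=1+u$ this is exactly Definition~\ref{def:solution}. The chain rule in the triple and the convexity of $Q$ give
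\[
\frac12\frac d{dt}\|\rho_t-\nu\|_{-1}^2=\intt P(\rho_t)(\nu-\rho_t)\,dx\le\scrE(\nu)-\scrE(\rho_t)\,.\qedhere
\]
\end{proof}

\end{document}
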